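\documentclass[reqno]{article}
\usepackage{amssymb,amsthm,amsmath,enumerate}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rk}[thm]{Remark}

\newcommand{\R}{{\mathbb R}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\F}{{\mathcal F}}
\newcommand{\G}{{\mathcal G}}
\newcommand{\K}{{\mathcal K}}
\newcommand{\U}{{\mathcal U}}
\newcommand{\In}{{\mathcal I}}
\newcommand{\Rad}{{\rm Rad}}
\newcommand{\LPR}{{\rm LPR}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\e}{\varepsilon}
\newcommand{\ii}{{\rm i}}

\begin{document}

\title{Banach spaces with and without the\\ Littlewood-Paley-Rubio de Francia property}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a Banach lattice has the property $\LPR_p$, $2<p<\infty$, if and only if it is $2$-convex and the dual of its $2$-concavification has the Hardy-Littlewood property. We also prove that $\LPR_2$ characterises Hilbert spaces, and that the Schatten classes $S^q$, $q\ne2$, fail $\LPR_p$ for every $p$. Thus UMD and type $2$ do not imply $\LPR_p$. For spaces with Pisier's $\alpha$-property, we characterise $\LPR_p$ by a martingale inequality and show that it is independent of $2<p<\infty$.
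\end{abstract}

\section{Introduction}

Let $X$ be a complex Banach space. For an interval $I\subseteq\R$, let $S_I$ be the Fourier multiplier with symbol $\chi_I$. Let $(\e_j)$ be a Rademacher sequence and $\Rad(X)$ the corresponding space of $X$-valued sums. Given $2\le p<\infty$, one says, after \cite{BGT}, that $X$ has the {\it $\LPR_p$ property} if
\begin{equation}\label{LPR}
\Big\|\sum_j\e_jS_{I_j}f\Big\|_{L^p(\R;\Rad(X))}\le c\,\|f\|_{L^p(\R;X)},\quad\forall\;f\in L^p(\R;X),
\end{equation}
uniformly over all finite families $(I_j)$ of disjoint intervals. The theorem of Rubio de Francia \cite{R85} is the case $X=\mathbb C$.

Estimate \eqref{LPR} forces $X$ to be UMD and of type $2$, and these two conditions suffice when the intervals have equal length \cite{HTY}. Potapov, Sukochev and Xu \cite{PSX} obtained \eqref{LPR}, for $2<p<\infty$, in every Banach lattice whose $2$-concavification $X_{(2)}$ is a UMD Banach space; see \cite{ALV} for a weighted version. They also showed that $\LPR_q$ implies $\LPR_p$ for $p\ge q$. They recorded two open questions: whether UMD and type $2$ imply $\LPR_p$, and whether the property depends on $p$. The first question, and especially the case of the Schatten classes, is still listed as open in \cite{CH}; see also \cite{DLV}. The paper \cite{CH} disproves an analogue for Schatten classes on Vilenkin groups. It uses intervals of equal length, for which the trigonometric estimate is true.

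We shall show that a Banach lattice has $\LPR_p$, $2<p<\infty$, exactly when it is $2$-convex and $(X_{(2)})^*$ has the Hardy-Littlewood property (Theorem~\ref{lattice}). A lattice is UMD precisely when both it and its dual have the latter property \cite{R86,GMT}. So one half of the hypothesis of \cite{PSX} is superfluous and the other half is necessary. The sufficiency would follow by extrapolation from an $L^2(w)$ bound for $A_1$ weights, but that bound has recently been disproved \cite{SS,Krol}. We use Garsia's inequality along a random walk instead.

We shall also show that $\LPR_2$ holds only in spaces isomorphic to a Hilbert space, and that $\ell^2(\ell^4)$ has $\LPR_p$ for no $p$ (Theorem~\ref{endpoint}). These statements have forerunners in the theory of stochastic convolutions. The condition on $(X_{(2)})^*$ and counterexamples of this kind appear there in \cite{NVW}, and the characterisation of Hilbert spaces at $p=2$ appears in \cite[Theorem~4.9]{LNVW}. By a different, combinatorial, argument we prove that the Schatten class $S^q$, $q\neq2$, has $\LPR_p$ for no $p$ (Theorem~\ref{schatten}).

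Finally, we extend the characterisation of lattices to all spaces with the $\alpha$-property, that is, those in which sums $\sum\e_j\e'_kx_{jk}$ and $\sum\e_{jk}x_{jk}$ have equivalent norms (Theorem~\ref{general}). For these spaces $\LPR_p$ does not depend on $p\in(2,\infty)$. We have not been able to decide this last point without the $\alpha$-property.

We refer to \cite{LT} for Banach lattices and to \cite{HNVW} for UMD spaces and random sums.

\section{Covariances and Garsia's inequality}

It suffices to test all our estimates on functions with values in a finite dimensional subspace $E\subseteq X$. Constants will never depend on $E$.

A {\it covariance} is a positive semidefinite Hermitian form on $E^*$. For $x\in E$, let $\kappa(x)$ be the covariance $x^*\mapsto|x^*(x)|^2$. Every covariance is a finite sum $a=\sum\kappa(x_i)$, and we put
$$\Phi(a)=\E\Big\|\sum_i\gamma_ix_i\Big\|^2,$$
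where the $\gamma_i$ are independent standard complex Gaussian variables. The law of the Gaussian sum depends only on $a$. The function $\Phi$ is continuous, increasing and positively homogeneous, and $\Phi^{1/2}$ is subadditive. If $X$ has type $2$, then $\Phi(\sum\kappa(x_i))\sim\|\sum\e_ix_i\|_{\Rad(X)}^2$ and
\begin{equation}\label{jensen}
\Phi\Big(\sum_ia_i\Big)\le c\sum_i\Phi(a_i),\qquad\text{hence}\qquad\Phi\big(\E(a\,|\,\G)\big)\le c\,\E\big(\Phi(a)\,|\,\G\big).
\end{equation}

Let $\T=\R/\Z$. On $\T^N$, let $\F_n$ be the $\sigma$-algebra generated by the first $n$ coordinates and $\E_n$ the conditional expectation, $0\le n\le N$. A {\it cylinder of level $n$} is a set $\Z^n\times\{\omega\}$ with $\omega\in\Z^{N-n}$. We write $S_I$ also for the Fourier projection onto $I\subseteq\Z^N$. If $\In$ is a set of cylinders of level $n$, then Parseval's identity in the last $N-n$ variables gives
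\begin{equation}\label{parseval}
\sum_{I\in\In}\kappa(S_If)=\E_n\,\kappa(S_{\bigcup\In}f).
\end{equation}

\begin{lem}\label{cyl}
Let $X$ have $\LPR_{2r}$, $1\le r<\infty$. Let $(f_j)$ be a finite sequence in $L^\infty(\T^N;E)$ and, for each $j$, let $\In_j$ be a family of disjoint cylinders of arbitrary levels. Then
$$\Big\|\Phi\Big(\sum_j\sum_{I\in\In_j}\kappa(S_If_j)\Big)\Big\|_r\le c\,\Big\|\Phi\Big(\sum_j\kappa(f_j)\Big)\Big\|_r .$$
In particular, by \eqref{parseval},
\begin{equation}\label{doob}
\Big\|\Phi\Big(\sum_n\E_n\kappa(f_n)\Big)\Big\|_r\le c\,\Big\|\Phi\Big(\sum_n\kappa(f_n)\Big)\Big\|_r .
\end{equation}
\end{lem}

\begin{proof}
By monotone convergence and density, we may take the families finite and the functions to be trigonometric polynomials.

Consider first one function $f$. Cylinders are intervals for the lexicographic order in which the last coordinate counts most. If $v=(L,L^2,\dots,L^N)$ with $L$ large, then $k\mapsto k\cdot v$ is strictly increasing on the spectrum of $f$. Take a Schwartz function $\varphi\ne0$ with spectrum close to $0$ and put $g_t(s)=\varphi(s)f(t+sv)$. There are disjoint intervals $\tilde I\subset\R$ such that $S_{\tilde I}g_t(s)=\varphi(s)(S_If)(t+sv)$. Apply \eqref{LPR} to $g_t$, raise to the power $2r$ and integrate over $t\in\T^N$.

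In general, apply this case on $\T^{N+1}$ to $\sum_j\gamma_je^{2\pi\ii jt_{N+1}}f_j$ and the cylinders $I\times\{j\}$, $I\in\In_j$. Average the $r$-th powers over $(\gamma_j)$, using \eqref{jensen} on the left and the equivalence of Gaussian moments on the right.
\end{proof}

\begin{defi}
Let $1\le r<\infty$. A space $X$ of type $2$ has {\it property $G_r$} if there is a constant $c$ for which the following holds. Whenever $F,a_0,\dots,a_N$ are bounded covariance-valued functions on $\T^N$, each $a_n$ is $\F_n$-measurable and
\begin{equation}\label{potential}
\E_n\sum_{m\ge n}a_m\le\E_nF,\qquad 0\le n\le N,
\end{equation}
we have $\|\Phi(\sum_na_n)\|_r\le c\,\|\Phi(F)\|_r$.
\end{defi}

For $X=\mathbb C$ this is Garsia's inequality \cite{Garsia}, which holds with $c=r$.

\begin{lem}\label{suff}
A UMD space with the $\alpha$-property and property $G_r$ has $\LPR_{2r}$.
\end{lem}

\begin{proof}
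We use the dyadic decomposition of \cite[Lemma~1 and Remark~2]{PSX}, which requires only UMD and the $\alpha$-property. It reduces \eqref{LPR} to finite families $\In$ for which $\sum_{I\in\In}\chi_{2I}$ is bounded by an absolute constant. Here $2I$ is the concentric double of $I$.

Fix a Schwartz function $\psi$ with $\chi_{[-1/2,1/2]}\le\hat\psi\le\chi_{[-1,1]}$, and let $\hat\psi_I$ be its affine image adapted to $I$. We have $S_If=S_I(\psi_I*f)$, and the operators $S_I$ form an $R$-bounded family \cite{CPSW}. Hence it is enough to prove \eqref{LPR} with $\psi_I*f$ in place of $S_If$, for Schwartz functions $f:\R\to E$. After a dilation, $1\le|I|<2^N$ for all $I\in\In$. For $0\le n<N$ put
$$y_n=2^{-n},\qquad A_n=\sum_{2^n\le|I|<2^{n+1}}\kappa(\psi_I*f).$$
We must show that $\|\Phi(\sum A_n)\|_r\le c\|f\|_{2r}^2$.

Let $K_y(s)=y/(\pi(y^2+s^2))$ be the Poisson kernel. We claim that
\begin{equation}\label{poisson}
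A_n\le c\,K_{y_n}*A_n\qquad\text{and}\qquad\sum_{m\ge n}K_{y_n}*A_m\le c\,K_{y_n}*\kappa(f).
\end{equation}
Evaluating the forms at $x^*$, we may assume that $f$ is scalar. The first inequality follows from Cauchy-Schwarz, since $\psi_I*f=\psi_{2I}*\psi_I*f$ and $|\psi_{2I}|\le cK_{y_n}$.

After translation and dilation, the second inequality says that $f\mapsto(\psi_I*f)_{|I|\ge1}$ is bounded from $L^2(K_1)$ to $\ell^2(L^2(K_1))$. On the Fourier side, the adjoint is the map $(g_I)\mapsto\sum\hat\psi_Ig_I$ from $\ell^2(W^{1,2})$ to the Sobolev space $W^{1,2}$. It is bounded because $|\hat\psi_I|+|\hat\psi_I'|\le c\chi_{2I}$ and the intervals $2I$ have bounded overlap. This proves \eqref{poisson}.

Put $y_N=0$, and let $\zeta_k$ be a function of the $k$-th coordinate of $\T^N$ whose law has density $K_{y_{k-1}-y_k}$. For $s\in\R$ set
$$\xi_n=s+\zeta_1+\dots+\zeta_n,\qquad a_n=A_n(\xi_n),\qquad a_N=0,\qquad F=\kappa(f(\xi_N)).$$
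For $m>n$, the increment $\xi_m-\xi_n$ has density $K_{y_n-y_m}\le2K_{y_n}$. So \eqref{poisson} gives
$$\E_n\sum_{m\ge n}a_m\le c\,\big(K_{y_n}*\kappa(f)\big)(\xi_n)=c\,\E_nF,\qquad n<N.$$
Applying $G_r$ and integrating in $s$, we obtain
$$\int_{\T^N}\int_\R\Phi\Big(\sum_nA_n(\xi_n)\Big)^rds\,dt\le c\,\|f\|_{2r}^{2r}.$$
Take $\xi_N$ as the variable of the inner integral, and then move the average over $\T^N$ inside $\Phi$ by \eqref{jensen}. This yields $\|\Phi(\sum K_{y_n}*A_n)\|_r\le c\|f\|_{2r}^2$. The first inequality in \eqref{poisson} finishes the proof.
\end{proof}

The random walk above is a discrete substitute for the Brownian motion in Meyer's approach to Littlewood-Paley inequalities \cite{Meyer}.

\section{The LPR property of Banach lattices}

A $2$-convex lattice $X$ will be renormed so that its convexity constant is one. Its $2$-concavification $X_{(2)}$, with norm $\|\,|y|^{1/2}\|_X^2$, is then a Banach lattice.

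A Banach lattice $Z$ has the {\it Hardy-Littlewood property} \cite{GMT} if the lattice maximal operators formed from finitely many radii are uniformly bounded on $L^s(\R;Z)$ for one, equivalently every, $1<s<\infty$. One may equally use the dyadic maximal operator. Approximating by dyadic step functions, we see that the property is equivalent to the estimate
\begin{equation}\label{HL}
\big\|\sup_n\E_nw\big\|_{L^s(\T^N;Z)}\le c\,\|w\|_{L^s(\T^N;Z)},\qquad w\ge0,
\end{equation}
with $c$ independent of $N$.

\begin{thm}\label{lattice}
For a Banach lattice $X$ the following are equivalent.
\begin{enumerate}[\rm i)]
\item $X$ has $\LPR_p$ for some $2<p<\infty$.
\item $X$ has $\LPR_p$ for every $2<p<\infty$.
\item $X$ is $2$-convex and $(X_{(2)})^*$ has the Hardy-Littlewood property.
\end{enumerate}
\end{thm}

\begin{proof}
A lattice has type $2$ if and only if it is $2$-convex and has finite concavity. In that case, with $Y=X_{(2)}$, the Khintchine-Maurey inequality \cite[Theorem~1.d.6]{LT} reads
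\begin{equation}\label{KM}
\Phi\Big(\sum\kappa(x_i)\Big)\sim\Big\|\sum|x_i|^2\Big\|_Y .
\end{equation}

Assume i) and put $r=p/2$. Then $X$ has type $2$, and \eqref{doob} applied to $f_n=F_n^{1/2}$ gives
$$\Big\|\sum_n\E_nF_n\Big\|_{L^r(Y)}\le c\,\Big\|\sum_nF_n\Big\|_{L^r(Y)}$$
for step functions $F_n\ge0$. Let $w\ge0$ and $F\ge0$ be step functions with values in $Y^*$ and $Y$. By the formula for the supremum of functionals,
$$\E\big\langle\sup_n\E_nw,F\big\rangle=\sup\Big\{\E\Big\langle w,\sum_n\E_nF_n\Big\rangle:\ F_n\ge0,\ \sum_nF_n=F\Big\}.$$
This proves \eqref{HL} for $Z=Y^*$ and $s=r'$, so iii) holds.

Since ii) trivially implies i), it remains to deduce from iii) the hypotheses of Lemma~\ref{suff} for every $1<r<\infty$. A lattice with the Hardy-Littlewood property has nontrivial convexity \cite{GMT}. Hence $Y$ and $X$ have finite concavity, and $X$ is order continuous, has type $2$ and has the $\alpha$-property. Each separable subspace of $X$ lies in a band with a weak unit, and iii) passes to bands. We may therefore regard $X$, $Y$ and $Y^*$ as K\"othe function spaces on a measure space $\Omega$ \cite[Theorem~1.b.14]{LT}.

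The UMD property follows from Rubio de Francia's iteration. Let $M$ be the dyadic maximal operator on $L^2(\{0,1\}^N;Y^*)$. For $w\ge0$ put $W=\sum_{k\ge0}(2\|M\|)^{-k}M^kw$. Then $w\le W$, $\|W\|\le2\|w\|$ and $MW\le2\|M\|W$. Thus the functions $W(\cdot,\omega)$ are dyadic $A_1$ weights with a uniform constant. The scalar weighted estimate for a martingale transform $T$ gives
$$\E\langle w,|Tf|^2\rangle\le c\,\E\langle W,|f|^2\rangle .$$
So the dyadic martingale transforms are uniformly bounded on $L^4(X)$, and $X$ is UMD.

We turn to $G_r$. Choosing representatives for a basis of $E$, we view each $\omega\in\Omega$ as a functional on $E$. Evaluation at these functionals sends a covariance $a$ to a function $\tilde a\in Y$. This map is linear and positive, and $\Phi(a)\sim\|\tilde a\|_Y$ by \eqref{KM}. Suppose \eqref{potential} holds. Let $w\ge0$ be a $Y^*$-valued step function, and put $w_n=\sup_{k\le n}\E_kw$ and $w_{-1}=0$. The increments $w_n-w_{n-1}$ are positive and $\F_n$-measurable, so
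\begin{align*}
\E\Big\langle w,\sum_m\tilde a_m\Big\rangle&\le\sum_m\E\langle w_m,\tilde a_m\rangle=\sum_n\E\Big\langle w_n-w_{n-1},\sum_{m\ge n}\tilde a_m\Big\rangle\\
&\le\E\langle w_N,\tilde F\rangle\le c\,\|w\|_{L^{r'}(Y^*)}\|\tilde F\|_{L^r(Y)},
\end{align*}
by \eqref{HL}. Taking the supremum over $w$ gives $G_r$.
\end{proof}

\begin{rk}
The lattice $X=(\bigoplus_n\ell^{2+1/n})_{\ell^4}$ satisfies iii), because the Fefferman-Stein inequality in $L^2(\ell^s)$ is uniform for $3\le s\le\infty$. Its $2$-concavification has trivial type, so it is not UMD.
\end{rk}

\section{The LPR property at $p=2$}

\begin{thm}\label{endpoint}
For a Banach space $X$ the following are equivalent.
\begin{enumerate}[\rm i)]
\item $X$ has $\LPR_2$.
\item $\ell^2(X)$ has $\LPR_p$ for some $2\le p<\infty$.
\item $X$ is isomorphic to a Hilbert space.
\end{enumerate}
\end{thm}

\begin{proof}
Plancherel's theorem shows that iii) implies i), and Fubini's theorem that i) implies ii) with $p=2$.

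Assume ii). Then $X$ has type $2$. By density of step functions, $L^2(\T^N;X)$ has $\LPR_p$ uniformly in $N$. Given an $X$-valued trigonometric polynomial $f$, apply Lemma~\ref{cyl} to the single function $t\mapsto f(t+\cdot)\in L^2(\T^N;X)$. Both integrands are independent of $t$, and we obtain the estimate of that lemma for $f$ with $r=1$. The second part of its proof then gives \eqref{doob} in $X$ with $r=1$.

Let $x_0,\dots,x_N\in X$. Put $Q_n=\{t:\ t_1,\dots,t_n\in[0,1/2)\}$, $Q_{N+1}=\emptyset$ and $f_n=2^{N/2}\chi_{Q_N}x_n$. Then $\E_n\kappa(f_n)=2^n\chi_{Q_n}\kappa(x_n)$. Keeping only the $n$-th term on $Q_n\setminus Q_{n+1}$, we deduce from \eqref{doob} that
$$\frac12\sum_n\|x_n\|^2\le c\,\Phi\Big(\sum_n\kappa(x_n)\Big).$$
So $X$ has cotype $2$, and Kwapie\'n's theorem gives iii).
\end{proof}

Thus, for $2<q<\infty$, the space $\ell^q$ has $\LPR_p$ exactly when $p>2$. The UMD lattice $\ell^2(\ell^q)$, which has type $2$, has it for no $p$.

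\section{The LPR property of Schatten classes}

\begin{thm}\label{schatten}
Let $1\le q<\infty$ and $2\le p<\infty$. The Schatten class $S^q$ has $\LPR_p$ if and only if $q=2$.
\end{thm}

We shall construct a matrix with orthonormal rows whose Schatten norm becomes large when the rows are cut into segments and each segment is made a separate row. Two lemmas are needed. Write $[n]=\{1,\dots,n\}$; ``increasing'' means strictly increasing. The first lemma is due to Jakobsen \cite{Jak}. We include a short proof.

\begin{lem}\label{ramsey}
Let $n\ge1$ and $\e>0$. There are increasing maps $t^1,\dots,t^M:[2n]\to\N$ and $\phi^1,\dots,\phi^M:[n]\to\N$ with the following property. For every increasing $\alpha:[n]\to[2n]$ there is a permutation $\pi_\alpha$ of $[M]$ such that $t^l\circ\alpha=\phi^{\pi_\alpha(l)}$ for all but at most $\e M$ values of $l$.
\end{lem}

\begin{proof}
Let $\mathcal S$ be the set of increasing maps $[n]\to\N$ and let $\iota:[n]\to[2n]$ be the inclusion. To each increasing $t:[2n]\to\N$ attach the vector
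$$v_t=(\delta_{t\circ\alpha}-\delta_{t\circ\iota})_\alpha\in\bigoplus\nolimits_\alpha\ell^1(\mathcal S).$$
A functional on this space is a finite family of bounded functions on $\mathcal S$. By Ramsey's theorem, there is a set of $2n$ integers on whose $n$-element subsets each of these functions is as nearly constant as we wish. So no functional strictly separates $0$ from the vectors $v_t$, and $0$ lies in their closed convex hull.

Hence some average $M^{-1}\sum_lv_{t^l}$, with repetitions allowed, has all its components of norm at most $\e$. Put $\phi^l=t^l\circ\iota$. For each $\alpha$, the lists $(t^l\circ\alpha)_l$ and $(\phi^l)_l$ agree as multisets up to $\e M$ entries.
\end{proof}

An {\it array of depth $d$} is a family of vectors $x_{i,m}\in\R^n$, $1\le i\le N$, $0\le m\le d$, with nonnegative coordinates, such that:
\begin{enumerate}[(a)]
\item for each $i$, the set $[n]$ splits into successive, possibly empty, intervals $J_{i,0},\dots,J_{i,d}$ with $x_{i,m}$ supported in $J_{i,m}$;
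\item the {\it rows} $x_i=\sum_m(-1)^mx_{i,m}$ are orthonormal;
\item for each $i$ there is $0\le k_i\le d$ with $\|x_{i,m}\|^2=2^{-k_i}\binom{k_i}m$ for all $m$.
\end{enumerate}
We attach to an array the matrix $B=\sum_{i,m}x_{i,m}x_{i,m}^T$.

\begin{lem}\label{array}
For every $d$ there is an array of depth $d$ with $N^{-1}\tr B^2\ge\sqrt d/10$.
\end{lem}

\begin{proof}
Start from the array of depth $0$ with $n=N=1$. It suffices to pass from any array of depth $d$ to one of depth $d+1$ while increasing $N^{-1}\tr B^2$ by at least $1/(10\sqrt{d+1})$. We do so by an interlaced form of the Rudin-Shapiro recursion.

For each $i$ choose increasing maps $\alpha_i,\beta_i:[n]\to[2n]$ such that the sets
$$\alpha_i(J_{i,0}),\ \beta_i(J_{i,0}),\ \alpha_i(J_{i,1}),\ \beta_i(J_{i,1}),\ \dots$$
are disjoint and follow one another from left to right. Apply Lemma~\ref{ramsey}. Take $M$ ``left'' and $M$ ``right'' copies of the array, on $2M$ disjoint sets of coordinates. Give the $k$-th coordinate of the $l$-th copy, left or right, the height $\phi^l(k)$. Order all $2Mn$ coordinates by height, breaking ties arbitrarily.

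Call $(i,l)$ {\it good} if $t^l\circ\alpha_i=\phi^{\pi_{\alpha_i}(l)}$ and $t^l\circ\beta_i=\phi^{\pi_{\beta_i}(l)}$. For each $i$, at least $(1-2\e)M$ values of $l$ are good. For a good pair, let $u_m$ be the vector $x_{i,m}$ in the left copy number $\pi_{\alpha_i}(l)$, and let $v_m$ be the same vector in the right copy number $\pi_{\beta_i}(l)$. Set $u_m=v_m=0$ for $m\notin[0,d]$. By the choice of heights, the supports of $u_0,v_0,u_1,v_1,\dots$ follow one another from left to right. Consequently both sequences
$$y_m=\frac{u_m+v_m}{\sqrt2},\qquad z_m=\frac{v_{m-1}+u_m}{\sqrt2},\qquad0\le m\le d+1,$$
satisfy (a). They satisfy (c) with $k_i$ and $k_i+1$ respectively. Their alternating sums are $(u\pm v)/\sqrt2$, where $u$ and $v$ are the two copies of $x_i$. No row of any copy is used twice, so (b) holds as well. These sequences, over all good pairs, form an array of depth $d+1$. Its number of rows $N'$ is twice the number of good pairs, so $N'\le2MN$.

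The matrix attached to the new array is $B'=D+C+C^T$, where
$$D=\sum_{\rm good}\sum_m(u_mu_m^T+v_mv_m^T),\qquad C=\frac12\sum_{\rm good}\sum_mu_m(v_m+v_{m-1})^T .$$
The matrices $D$, $C$ and $C^T$ have disjoint supports. Hence $\tr B'^2=\|D\|_2^2+2\|C\|_2^2$.

We have $\tr B^2=\sum\langle x_{i,m},x_{i',m'}\rangle^2$. Any two indices $i,i'$ are both used in at least $(1-4\e)M$ left copies and in as many right copies. Therefore
$$\|D\|_2^2\ge2(1-4\e)M\tr B^2 .$$
For each good pair, (c) gives
$$\sum_m\|u_m\|^2\|v_m\|^2=4^{-k_i}\binom{2k_i}{k_i}\ge\frac1{2\sqrt{d+1}}.$$
All coordinates are nonnegative, so we may discard the cross terms in $\|C\|_2^2$ and get $\|C\|_2^2\ge\frac14\cdot\frac{N'}2\cdot\frac1{2\sqrt{d+1}}$. Altogether,
$$\frac{\tr B'^2}{N'}\ge(1-4\e)\frac{\tr B^2}N+\frac1{8\sqrt{d+1}}.$$
It remains to take $\e$ small enough.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{schatten}]
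The space $S^2$ is a Hilbert space, and $S^q$ does not have type $2$ for $q<2$. Suppose that $q>2$ and that $S^q$ has $\LPR_p$. Take an array from Lemma~\ref{array}, with $d\ge1$, and let $A$ be the $N\times n$ matrix with rows $x_i$. For a positive matrix $G$ write $|G|_s=(N^{-1}\tr G^s)^{1/s}$. Then
\begin{equation}\label{lower}
|B|_1=1,\qquad|B|_2\ge d^{1/4}/\sqrt{10}.
\end{equation}
All constants below are independent of $d$.

Let $\varphi\neq0$ be a Schwartz function with spectrum in $(-1/2,1/2)$. With $e_{ik}$ the matrix units, put
$$f(t)=\varphi(t)\sum_{i,k}A_{ik}\,e^{2\pi\ii(ni+k)t}e_{ik},\qquad I_{i,m}=ni+J_{i,m}+[-1/2,1/2).$$
The intervals $I_{i,m}$ are disjoint. The matrix $f(t)$ is $\varphi(t)A$ multiplied on both sides by diagonal unitaries, so $\|f(t)\|_q=|\varphi(t)|N^{1/q}$. If $D_t={\rm diag}(e^{2\pi\ii kt})$, then
$$\sum_{i,m}\big(S_{I_{i,m}}f(t)\big)^*S_{I_{i,m}}f(t)=|\varphi(t)|^2D_t^*BD_t .$$
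For any matrices $y_j$, the triangle inequality in $S^{q/2}$ gives $\|\sum y_j^*y_j\|_{q/2}\le\E\|\sum\e_jy_j\|_q^2$. Thus \eqref{LPR} implies $|B|_{q/2}\le c$. Since $|B|_1=1$, we may fix $1<r<2$ such that
\begin{equation}\label{small}
|B|_r\le c.
\end{equation}

Next we show that, for all $1<s<\infty$ and $\delta>0$,
\begin{equation}\label{upper}
|B|_s\le c_{s,\delta}\,d^{1/2+\delta}.
\end{equation}
The operation of keeping one interval of entries in each row of a matrix is, after reordering rows separately for each term, a difference of two block triangular truncations. By Macaev's theorem \cite{GK}, it is bounded on $S^{2s}$ with a constant depending only on $s$. Applying it to $A$, we find that
$$\Big|\sum_ix_{i,m(i)}x_{i,m(i)}^T\Big|_s\le c_s$$
for any choice of indices $m(i)$. Write $B=B_1+B_2$, where $B_1$ collects the terms with $|m-k_i/2|\le d^{1/2+\delta}$. Then $|B_1|_s\le3c_sd^{1/2+\delta}$ and $|B_2|_{2s}\le c_{2s}(d+1)$. By (c) and Hoeffding's inequality, $|B_2|_1\le2\exp(-2d^{2\delta})$. H\"older's inequality now bounds $|B_2|_s$ uniformly in $d$, and \eqref{upper} follows.

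Finally, for $s>2$ define $\theta$ by $1/2=(1-\theta)/r+\theta/s$. By \eqref{lower}, \eqref{small} and \eqref{upper},
$$d^{1/4}/\sqrt{10}\le|B|_r^{1-\theta}|B|_s^\theta\le c_{s,\delta}\,d^{\theta(1/2+\delta)}.$$
As $s\to\infty$, $\theta$ tends to $1-r/2<1/2$. So we can fix $s$ and $\delta$ with $\theta(1/2+\delta)<1/4$. Letting $d\to\infty$ gives a contradiction.
\end{proof}

\section{The LPR property beyond lattices}

\begin{thm}\label{general}
Let $X$ be a Banach space.
\begin{enumerate}[\rm i)]
\item If $X$ has $\LPR_q$ for some $2\le q<\infty$, then $X$ has $G_r$ for every $1<r<\infty$.
\item If $X$ has the $\alpha$-property and $2<p<\infty$, then $X$ has $\LPR_p$ if and only if it is UMD and has $G_2$. In particular, for such $X$ the $\LPR_p$ property is independent of $p\in(2,\infty)$.
\end{enumerate}
\end{thm}

In view of Lemma~\ref{suff}, both parts follow from Lemmas~\ref{indep} and~\ref{nec} below. We proceed in three steps.

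\paragraph{Changing the exponent.}

\begin{lem}\label{indep}
If $X$ has $G_s$ for some $1\le s<\infty$, then it has $G_r$ for every $1<r<\infty$.
\end{lem}

\begin{proof}
Assume \eqref{potential}. Put $A=\sum a_n$, $h=\Phi(F)$ and $h_n=\E_nh$. Given $\lambda,\delta>0$, define
$$\sigma=\min\{n:\Phi(a_0+\dots+a_n)>\lambda\},\qquad\tau=\min\{n:h_n>\delta\lambda\},$$
with $\min\emptyset=N+1$. Set
$$a_n'=a_n\chi_{\{\sigma\le n<\tau\}},\qquad F'=\sum_{n=0}^N\E_n\big(F\chi_{\{\sigma<\tau=n+1\}}\big).$$
Fix $n$ and let $\rho=\max(\sigma,n)$. Since $\{\rho=k<\tau\}\in\F_k$, hypothesis \eqref{potential} gives
$$\E_n\sum_{m\ge n}a_m'\le\E_n\Big(\chi_{\{\rho<\tau\}}\sum_{m\ge\rho}a_m\Big)\le\E_n\big(F\chi_{\{\rho<\tau\}}\big)\le\E_nF'.$$
By \eqref{jensen}, $\Phi(F')\le c\sum\beta_m$, where $\beta_m=\E_m(h\chi_{\{\sigma<\tau=m+1\}})$. Moreover,
$$\E_n\sum_{m\ge n}\beta_m=\E_n\big(h_\rho\chi_{\{\rho<\tau\}}\big)\le\delta\lambda\,\E_n\chi_{\{\sigma\le N\}}.$$
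Property $G_s$, followed by the scalar Garsia inequality, now yields
$$\Big\|\Phi\Big(\sum_na_n'\Big)\Big\|_s\le c\,\delta\lambda\,\mathbb P(\Phi(A)>\lambda)^{1/s}.$$
If $\Phi(A)>4\lambda$ and $\tau=N+1$, then $\Phi(\sum a_n')>\lambda$, because $\Phi^{1/2}$ is subadditive. Hence
$$\mathbb P\big(\Phi(A)>4\lambda,\ \max_nh_n\le\delta\lambda\big)\le c\,\delta^s\,\mathbb P(\Phi(A)>\lambda).$$
Integrate against $\lambda^{r-1}d\lambda$ with $\delta$ small, and apply Doob's inequality to $(h_n)$.
\end{proof}

\paragraph{Turning a projection into a Fourier projection.}

In what follows, finite sets carry the uniform probability and all Hilbert spaces are finite dimensional. The next lemma borrows two ideas from quantum information theory. Swapping with many copies of a state is taken from \cite{LMR}, and condition (b) is modelled on \cite{KL}.

\begin{lem}\label{measure}
Let $\Omega$ be a finite set, $\K=L^2(\Omega;H)$ and $\e>0$. There exist an integer $k$, a finite set $\Gamma=\U^L\times\Z_2^L$, a map $j:\Gamma\to\{0,\dots,k\}$, a Fourier projection $R$ in the variables $\Z_2^L$, a Hilbert space $H'$ and scalars $\lambda_{\zeta\zeta'},\mu_{\zeta\zeta'}$ with the following property. For every orthogonal projection $P$ on $\K$ there is an isometry
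$$V=(V_\zeta)_{\zeta\in\Gamma}:\K\to L^2(\Gamma\times\Omega^{k+1};H')$$
such that:
\begin{enumerate}[\rm (a)]
\item $V_\zeta g(\omega_0,\dots,\omega_k)=v(\zeta,\omega)\,g(\omega_{j(\zeta)})$, where each $v(\zeta,\omega):H\to H'$ is an isometry;
\item $V_\zeta^*V_{\zeta'}=\lambda_{\zeta\zeta'}P+\mu_{\zeta\zeta'}(1-P)$;
\item $\|RV-VP\|\le\e$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $d=\dim\K$ and identify $\K$ with the first summand of $\K_1=\K\oplus\K$. The projection $P_1=P\oplus(1-P)$ has rank $d$. For an orthonormal basis $(e_i)$ of its range, put
$$\eta=d^{-1/2}\sum_ie_i\otimes\bar e_i\in\K_1\otimes\bar\K_1=L^2\big(\Omega;(H\oplus H)\otimes\bar\K_1\big).$$
We have $\|\eta(\omega)\|=1$ for every $\omega$, because $\tr(\chi_{\{\omega\}}P_1)=\dim H=d/|\Omega|$. Define an isometry
$$J:\K_1\to\K_1^{\otimes(k+1)}\otimes\bar\K_1^{\otimes k}=L^2(\Omega^{k+1};H'),\qquad Jg=g\otimes\eta^{\otimes k},$$
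where $g$ occupies the factor numbered $0$.

Let $\U$ consist of the transpositions of two factors $\K_1$, together with the negatives of the transpositions of two factors $\bar\K_1$. These are $k^2$ self-adjoint unitaries. Their mean $Z$ commutes with each of them, since the sum of all transpositions is central in the group algebra of a symmetric group. For $\zeta=(u_1,\dots,u_L,s_1,\dots,s_L)\in\Gamma$ put
$$W_\zeta=u_L^{s_L}\cdots u_1^{s_1},\qquad V_\zeta=W_\zeta J|_\K .$$
Up to a sign, $W_\zeta$ permutes the factors. Since $\|\eta(\omega)\|=1$, this gives (a).

The definition of $J$ makes sense for any projection $P_1$ of rank $d$. For a unitary $U$ on $\K_1$, each $W_\zeta$ commutes with $U^{\otimes(k+1)}\otimes\bar U^{\otimes k}$. Therefore conjugating $P_1$ by $U$ conjugates $J^*W_\zeta^*W_{\zeta'}J$ by $U$. In particular, the latter operator commutes with every unitary that commutes with $P_1$, so it equals $\lambda P_1+\mu(1-P_1)$. The scalars do not depend on $P_1$, since all projections of rank $d$ are conjugate. This gives (b).

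For $1\le i<i'\le k$, the transpositions $(i\,i')$ of the two kinds of factors agree on $\eta^{\otimes k}$. Hence $k^2ZJ=\sum_{i=1}^k(0\,i)J$. Projecting the $i$-th pair of factors onto $\eta$, we find
$$(0\,i)Jg=d^{-1}JP_1g+r_i,\qquad\|r_i\|\le\|g\|.$$
Here $r_i$ is orthogonal to $\eta$ in the $i$-th pair and has the factor $\eta$ in every other pair. Thus the $r_i$ are mutually orthogonal, and $\|dkZJ-JP_1\|\le d/\sqrt k$. Choose a number $\theta$ outside the spectrum of $Z$ with $1/3<dk\theta<2/3$, and let $\Pi=\chi_{(\theta,\infty)}(Z)$. Considering the range and the kernel of $P_1$ separately, we get
$$\|\Pi J-JP_1\|\le6d/\sqrt k .$$
Fix $k$ so that the right-hand side is at most $\e/2$.

Let $g$ be a unit vector with $Zg=zg$. The Fourier coefficient of $s\mapsto W_\zeta g$ at $\sigma\in\{\pm1\}^L$ is
$$\frac{1+\sigma_Lu_L}2\cdots\frac{1+\sigma_1u_1}2\,g .$$
Each factor is an orthogonal projection that preserves the eigenspace. Averaging successively over $u_L,\dots,u_1$, we see that the mean squared norm of this coefficient is $\prod_l(1+\sigma_lz)/2$. This is the law of $L$ independent signs with mean $z$. Let $R$ project onto the frequencies with $L^{-1}\sum\sigma_l>\theta$, and let $W=(W_\zeta)_\zeta$. By the law of large numbers, $\|RW-W\Pi\|\le\e/2$ for large $L$. As $W$ and $\Pi$ do not depend on $P$, neither does the choice of $L$. This gives (c).
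\end{proof}

\paragraph{The necessity of Garsia's inequality.}

\begin{lem}\label{nec}
If $X$ has $\LPR_{2r}$, $1\le r<\infty$, then $X$ has $G_r$.
\end{lem}

\begin{proof}
Assume \eqref{potential}. Averaging over the dyadic cubes of a given size commutes with every $\E_n$. By approximation, we may thus suppose that $F$ and the $a_n$ are functions of $x\in D^N$, with $D$ finite. For $g\in H\otimes E$, let $\kappa(g)$ be the sum of the covariances of its components in an orthonormal basis of $H$. Operators between Hilbert spaces act on their tensor products with $E$ in the obvious way. We say that an operator is {\it $n$-local} if it commutes with multiplication by scalar functions of $x_1,\dots,x_n$.

We first find a function $u:D^N\to H\otimes E$ and mutually orthogonal projections $P_0,\dots,P_N$ on $L^2(D^N;H)$ such that
\begin{equation}\label{model}
\kappa(u)=F,\qquad P_n\text{ is $n$-local},\qquad\E_n\kappa(P_nu)=a_n .
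\end{equation}
Start with any $u$ such that $\kappa(u)=F$. Suppose that $P_N,\dots,P_{n+1}$ have been found, and put $Q=1-\sum_{m>n}P_m$. By orthogonality on each fibre over $D^n$ and by \eqref{potential},
$$\E_n\kappa(Qu)=\E_n\Big(F-\sum_{m>n}a_m\Big)\ge a_n .$$
Hence there is an $n$-local operator $0\le T\le Q$ such that $\langle Tx^*(u),x^*(u)\rangle=a_n(x^*)$ on each fibre, for all $x^*\in E^*$. Replace $H$, $u$ and $P_m$ by $H\oplus H$, $u\oplus0$ and $P_m\oplus P_m$, and put
$$P_n=\begin{pmatrix}T&(T-T^2)^{1/2}\\(T-T^2)^{1/2}&Q-T\end{pmatrix}.$$
Descending induction on $n$ gives \eqref{model}.

Next we apply Lemma~\ref{measure} for $n=N,N-1,\dots,0$ in turn. At stage $n$ we have a space $\mathcal L_n=L^2(D^n\times\Omega_n;H_n)$, where $\Omega_n$ is a product of copies of the variables $x_{n+1},\dots,x_N$. We also have mutually orthogonal $m$-local projections $P_m^{(n)}$ on $\mathcal L_n$, for $m\le n$. At stage $N$ these are the $P_m$.

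Apply the lemma to $P_n^{(n)}$ on each fibre over $D^n$. The auxiliary objects in the lemma are the same for all fibres. We thus get a set $\Gamma_n$, a Fourier projection $R_n$ and isometries $V_\zeta^{(n)}:\mathcal L_n\to\mathcal L_{n-1}$, $\zeta\in\Gamma_n$, where $\mathcal L_{n-1}=L^2(D^n\times\Omega_n^{k+1};H_n')$. By (b), each $V_\zeta^{(n)*}V^{(n)}_{\zeta'}$ is a linear combination of $1$ and $P_n^{(n)}$, so it commutes with every $P_m^{(n)}$. For $m<n$, let $P_m^{(n-1)}$ be the projection onto the span of the spaces $V_\zeta^{(n)}P_m^{(n)}\mathcal L_n$, $\zeta\in\Gamma_n$. This projection is $m$-local. The commutation just noted shows that these projections are mutually orthogonal and that
$$P_m^{(n-1)}V_\zeta^{(n)}=V_\zeta^{(n)}P_m^{(n)} .$$
So the construction can continue.

Let $V=V^{(0)}\cdots V^{(N)}$, where $V^{(n)}$ acts trivially on the variables in $\Gamma_m$ for $m>n$. Then $V$ maps into functions on
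$$\Sigma=\Gamma_0\times\Sigma_1\times\Gamma_1\times\dots\times\Sigma_N\times\Gamma_N,$$
where $\Sigma_l$ collects all copies of $x_l$. Since $R_n$ commutes with $V^{(m)}$ for $m<n$, property (c) gives $\|R_nV-VP_n\|\le\e$. Consequently the projections $Q_n=R_n\prod_{m>n}(1-R_m)$ satisfy
\begin{equation}\label{close}
\|Q_nV-VP_n\|\le(N+1)\e .
\end{equation}

By (a), $Vg=v\cdot(g\circ b)$. Here $v$ is pointwise an isometry, and the $l$-th component of $b:\Sigma\to D^N$ is a coordinate of $\Sigma_l$ selected by the variables in $\Gamma_0,\dots,\Gamma_{l-1}$. Let $\G_n$ be the $\sigma$-algebra generated by the factors of $\Sigma$ that precede $\Gamma_n$. The map $b$ preserves measure, $(b_1,\dots,b_n)$ is $\G_n$-measurable, and $(b_{n+1},\dots,b_N)$ is independent of $\G_n$. Thus \eqref{model} gives
\begin{equation}\label{law}
\kappa(Vu)=F\circ b,\qquad\E\big(\kappa(VP_nu)\,|\,\G_n\big)=a_n\circ b .
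\end{equation}

Realise the coordinates of $\Sigma$, in the order displayed, as step functions of successive circle variables. For the coordinates in $\Z_2$ use $\chi_{[1/2,1)}$, so that the nontrivial character of $\Z_2$ has only odd frequencies. Then $R_n$ acts as a Fourier projection determined by the parities of the frequencies of the variables in $\Gamma_n$. So the $Q_n$ act as Fourier projections onto disjoint sets, and the $n$-th set is a union of cylinders of the level corresponding to $\G_n$. Lemma~\ref{cyl}, applied to the components of $Vu$, together with \eqref{parseval}, yields
$$\Big\|\Phi\Big(\sum_n\E\big(\kappa(Q_nVu)\,|\,\G_n\big)\Big)\Big\|_r\le c\,\|\Phi(F)\|_r .$$
By \eqref{close} and \eqref{law}, the $L^1$ distance between the sum on the left and $(\sum_na_n)\circ b$ tends to $0$ with $\e$. These functions take values in a fixed finite dimensional space, so the sum converges in law to $\sum_na_n$. Fatou's lemma gives $G_r$.
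\end{proof}

This completes the proof of Theorem~\ref{general}.

\begin{rk}
The characterisation in Theorem~\ref{general} ii) fails without the $\alpha$-property. Indeed, for $X=S^4$ the noncommutative Khintchine inequality gives $\Phi(a)\sim\|a^{\rm c}\|_2+\|a^{\rm r}\|_2$. Here $a^{\rm c}=\sum x_i^*x_i$ and $a^{\rm r}=\sum x_ix_i^*$ depend linearly and positively on $a=\sum\kappa(x_i)$. Under \eqref{potential},
$$\E\tr\Big(\sum_na_n^{\rm c}\Big)^2\le2\sum_n\E\tr\Big(a_n^{\rm c}\sum_{m\ge n}a_m^{\rm c}\Big)\le2\,\E\tr\Big(F^{\rm c}\sum_na_n^{\rm c}\Big),$$
and likewise for rows. By Cauchy-Schwarz, the UMD space $S^4$ has $G_2$. Yet it fails $\LPR_p$ by Theorem~\ref{schatten}.
\end{rk}

\end{document}
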